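\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\med}{-\hskip-1em\int}
\newcommand{\fh}{f_{\mathrm{hom}}}
\newcommand{\fd}{f_{\mathrm{Dir}}}

\begin{document}
\title[Failure of the local character of homogenization]
{Failure of the local character of homogenization: the polyconvex and the convex case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}
\small
\noindent{\bf Abstract.} We prove that a periodic composite may have no effective energy density. In every dimension $n\ge2$ we construct a periodic mixture of three isotropic, frame-indifferent, polyconvex materials such that no subsequence of the rescaled energies $\G$-converges to an integral functional. The materials can be chosen within Ball's existence theory, with infinite energy for non-positive determinant. They can also be chosen finite, with growth between $|\xi|^p$ and $|\xi|^q$, whenever $q$ is large and $q>np/(n-1)$. This ratio is optimal, since the homogenization theorem holds for $q<np/(n-1)$. In dimension three we also give a convex counter-example for every $p<2$.

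\medskip
\noindent{\bf R\'esum\'e.} Nous construisons un m\'elange p\'eriodique de trois mat\'eriaux polyconvexes, isotropes et objectifs, dont aucune $\G$-limite n'est une fonctionnelle int\'egrale. Pour $p$ grand, le seuil de croissance $q=np/(n-1)$ est optimal. Nous donnons aussi un contre-exemple convexe en dimension trois.

\medskip
\noindent{\bf Keywords:} homogenization, $G$-closure, $\G$-convergence, polyconvexity, nonlocal effects, Lavrentiev phenomenon, quasiregular maps.

\medskip
\noindent{\bf M.S.C.:} 35B27, 49J45, 74B20, 74Q05, 30C65.
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

\noindent In a composite, several materials alternate on a scale much smaller than the size of the body. Homogenization aims at replacing them by a single equivalent material. In the variational setting one starts from a stored energy density $f(y,\xi)$, periodic in $y$, and studies the $\G$-limit as $\e\to0$ of
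\[
F_\e(u):=\int f\Big(\frac x\e,\nabla u\Big)\,dx .
\]
A mixture of materials $W^{(1)},W^{(2)},\dots$ corresponds to $f=W_\chi:=\sum_i\chi^{(i)}(y)W^{(i)}(\xi)$, where the $\chi^{(i)}$ are the characteristic functions of a periodic partition.

The basic result is due to {\sc Braides} \cite{Br} and {\sc M\"uller} \cite{Mu}. If
\begin{equation}\label{pq}
c_1|\xi|^p-c_2\le f(y,\xi)\le c_3(1+|\xi|^q)
\end{equation}
with $q=p>1$, then the $\G$-limit is $\int\fh(\nabla u)\,dx$, where $\fh$ is obtained by minimizing over blocks of arbitrarily many cells. In particular the limit is \emph{local}: it is the integral of a density. The theory of $G$-closure, which asks for all the effective densities that given materials can produce, takes this fact as its starting point. {\sc Babadjian} and {\sc Barchiesi} \cite{BB} proved that, for convex materials with a common growth exponent, every effective density is at almost every point a limit of periodic ones $(W_\chi)_{\rm hom}$. For nonconvex materials, the examples of \cite{Mu} and \cite{BB} show that one cell is not enough to compute $\fh$. The multi-cell formula and the locality of the limit are untouched by those examples.

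The assumption $q=p$ excludes the materials of finite elasticity. The natural class there is that of {\sc Ball} \cite{Ba}: polyconvex, coercive densities which blow up as $\det\xi\to0^+$, with no upper bound. Each $F_\e$ then has minimizers, and it is a long-standing question whether the homogenization theorem extends to this class. The theorem has been extended to nonconvex integrands controlled from both sides by a convex function \cite{BD,AM,DG,APS}. For convex integrands no upper growth condition is needed when $p>n$ \cite{Mu}, or more generally when $p>n-1$, as proved by {\sc Ruf} and {\sc Sch\"affner} \cite{RS}.

\medskip
In this paper we answer the question in the negative. Let us describe the main result, Theorem \ref{main}. Let $n\ge2$ and $p>n$, and let $W_0$ be a standard material, for instance
\begin{equation}\label{neo}
W_0(\xi)=\frac np\Big[\Big(\frac{|\xi|^2}{n}\Big)^{p/2}-1\Big]-\log\det\xi
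\qquad(W_0(\xi)=+\infty\text{ if }\det\xi\le0).
\end{equation}
We construct three materials $W^{(i)}=W_0+\Psi^{(i)}$, where each $\Psi^{(i)}$ is a smooth polyconvex function of $|\xi|$ and $\det\xi$ which grows at most like $|\xi|^q$ and vanishes on a prescribed bounded set. We arrange them periodically, in layers if $n=2$ and in coaxial cylinders if $n\ge3$. For this mixture:
\begin{itemize}
\item[i)] no subsequence of $F_\e$ $\G$-converges to an integral functional;
\item[ii)] the multi-cell formulas with periodic and with affine boundary conditions give different values.
\end{itemize}
Both conclusions persist if the deformations are required to be injective. Thus periodic mixtures, which in \cite{BB} generate all effective densities, may themselves have none.

The construction works for every $q>np/(n-1)$ above a dimensional constant $q_0$. Conversely, we show in Theorem \ref{positive} that under \eqref{pq} with $q<np/(n-1)$ the homogenization theorem holds for every periodic integrand. For large $p$, the exponent
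\[
q=\frac{np}{n-1}
\]
is therefore the exact threshold. Convexity does not restore locality if the coercivity is weak. Theorem \ref{convex} gives, for $n=3$ and every $p<2$, a finite convex integrand with no local limit. Hence, for $n=3$, the exponent $n-1$ in \cite{RS} cannot be lowered.

\medskip
The mechanism is as follows. Each of the three materials penalizes a sequence of bands of values of $|\xi|$. Going from one cylinder to the next, the penalized band moves upwards and overlaps the previous one. A deformation of small energy must then either stay below all these bands, or stay above them all the way to the axis. In the second case the axis is mapped onto a snowflake curve. This costs a finite energy per unit length, and it is favorable when the fiber is strongly stretched. However, passing from one regime to the other along the axis costs an infinite energy. Each fiber makes a single choice for its whole length, and this is what makes the limit nonlocal.

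Nonlocal limits are well known when the contrast between the phases diverges as $\e\to0$ \cite{BeBo,CS}, and rigid mechanisms can impose constraints that no density describes \cite{Mi}. Here the integrand is independent of $\e$ and finite on all matrices of positive determinant. To our knowledge this is the first counter-example of this kind. Several ingredients come from earlier work. The Lavrentiev phenomenon in homogenization was studied by Zhikov, see \cite{JKO}, and a polyconvex penalty on the distortion was used in \cite{FHM} to produce it in elasticity. Section \ref{incomp} is in the spirit of the transition layer estimates of \cite{BJ}. Quasiconformal snowflake maps are classical \cite{Tu,DT}. The exponent $np/(n-1)$ and the gluing argument of Section \ref{below} come from relaxation theory \cite{FM,Kr}, and the singular solutions of Section \ref{cvx} are of the type found in \cite{Se}.

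Our three materials are not comparable with one another, and we claim nothing about integrands bounded above and below by multiples of a single nonconvex function. We also do not treat the endpoint $q=np/(n-1)$, nor the range $np/(n-1)<q\le q_0$.

\medskip
Section \ref{notations} collects notations and known facts. Section \ref{below} proves the homogenization theorem below the threshold. Section \ref{incomp} contains two lemmas on the incompatibility of small and large gradients. They are used in Section \ref{poly} to prove the main result. Section \ref{cvx} presents the convex counter-example.

\section{Notations and preliminaries}\label{notations}

\noindent We use the following notations:
\begin{itemize}
\item $Q:=(0,1)^n$ with $n\ge2$, and $x=(x_1,x')\in\Rb\times\Rb^{n-1}$;
\item $B_s(x)$ is the open ball of center $x$ and radius $s$, and $\med_B$ is the average over $B$;
\item $|\xi|$ is the Euclidean norm of a matrix, so that $|\det\xi|\le|\xi|^n$;
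\item $s_+:=\max\{s,0\}$;
\item a piecewise affine map is continuous and affine on each element of a finite partition of $Q$ into polyhedra.
\end{itemize}

\subsection{$\G$-convergence}
Let $f:\Rb^n\times\Rb^{m\times n}\to[0,+\infty]$ be a Borel function, $Q$-periodic in the first variable, which satisfies the lower bound in \eqref{pq} with $p>1$. For $U\subseteq Q$ open, set $F_\e(u,U):=\int_Uf(x/\e,\nabla u)\,dx$ on $W^{1,p}(U;\Rb^m)$, and $+\infty$ elsewhere in $L^1(U;\Rb^m)$. Define
\begin{align*}
F'(u,U)&:=\inf\Big\{\liminf_{k\to\infty}F_{\e_k}(u_k,U):\ \e_k\to0,\ u_k\to u\text{ in }L^1\Big\},\\
F''(u,U)&:=\inf\Big\{\limsup_{\e\to0}F_\e(u_\e,U):\ u_\e\to u\text{ in }L^1\Big\}.
\end{align*}
We omit $U$ when $U=Q$. Both functionals are lower semicontinuous in $L^1$. Every sequence $F_{\e_k}$ with $\e_k\to0$ has a $\G$-convergent subsequence, and the limit lies between $F'$ and $F''$; see \cite{DM}.

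\begin{definition}
We say that $f$ \emph{has a local effective energy} if there exist a sequence $\e_k\to0$ and a Borel function $f^*:Q\times\Rb^{m\times n}\to[0,+\infty]$ such that
\[
\G\text{-}\lim_{k\to\infty}F_{\e_k}(u)=\int_Qf^*(x,\nabla u)\,dx\quad\text{for every piecewise affine }u.
\]
\end{definition}

\subsection{Periodic homogenization}
The two multi-cell formulas are
\begin{align*}
\fh(\xi)&:=\inf_{j\ge1}\inf\Big\{\med_{(0,j)^n}f(y,\xi+\nabla\phi)\,dy:\ \phi\in W^{1,p}_{\rm per}((0,j)^n;\Rb^m)\Big\},\\
\fd(\xi)&:=\inf_{j\ge1}\inf\Big\{\med_{(0,j)^n}f(y,\xi+\nabla\phi)\,dy:\ \phi\in W^{1,p}_0((0,j)^n;\Rb^m)\Big\}.
\end{align*}
Clearly $\fh\le\fd$. Testing with $\xi x+\e\phi(x/\e)$ gives
\begin{equation}\label{RL}
F''(\xi x,U)\le|U|\,\fh(\xi)\qquad\text{if }|\partial U|=0.
\end{equation}

\subsection{Quasiregular maps}
A map $w\in W^{1,n}_{\rm loc}(U;\Rb^n)$ is \emph{quasiregular} if $|\nabla w|^n\le C\det\nabla w$ a.e.\ for some constant $C$. We use two classical results of Reshetnyak; see \cite{Re,Ri}.

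\begin{theorem}\label{resh}
{\rm i)} If $w_k\rightharpoonup w$ in $W^{1,n}(U;\Rb^n)$, then $\det\nabla w_k\to\det\nabla w$ in the sense of distributions.

{\rm ii)} A nonconstant quasiregular map on a connected open set has a continuous representative, which is open, discrete and sense-preserving. In particular it is not constant on any ball.
\end{theorem}

\section{Local character below the critical exponent}\label{below}

\noindent We first show that locality holds when the gap between the exponents is small.

\begin{theorem}\label{positive}
Assume \eqref{pq} with $1<p\le q<np/(n-1)$. Then $\fh=\fd$, and
\[
F'(u)=F''(u)=\int_Q\fh(\nabla u)\,dx\qquad\text{for every }u\in W^{1,q}(Q;\Rb^m).
\]
\end{theorem}

\begin{proof}
{\bf Step 1.} Let $T_r:=(-r/2,r/2)^n$. We claim that if $\e_k\to0$, $y_k\in\Rb^n$ and $w_k\to\xi x$ in $L^1(T_1)$, then
\begin{equation}\label{glue}
\liminf_{k\to\infty}\int_{T_1}f(y_k+x/\e_k,\nabla w_k)\,dx\ge\fd(\xi).
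\end{equation}
We may assume that the energies converge to a finite limit. Then $\phi_k:=w_k-\xi x$ is bounded in $W^{1,p}$ and tends to $0$ in $L^p$. Fix $\delta\in(0,1/2)$. By Fubini's theorem there are $r_k\in(1-\delta,1)$ such that the trace of $\phi_k$ on $\partial T_{r_k}$ is bounded in $W^{1,p}$ and tends to $0$ in $L^p$. Since $n/q>(n-1)/p$, the embedding of $W^{1,p}(\partial T_1)$ into $W^{1-1/q,q}(\partial T_1)$ is compact, so these traces tend to $0$ in $W^{1-1/q,q}$.

We can therefore redefine $\phi_k$ outside $T_{r_k}$ so that it vanishes outside $T_{1+\delta}$ and tends to $0$ in $W^{1,q}(T_{1+\delta}\setminus\overline T_{r_k})$. The cube $T_{1+\delta}$ is contained in a cube made of periodicity cells, of side at most $1+\delta+2\e_k$. Using $\phi_k$ as a test function on this cube and applying \eqref{pq}, we get
\[
\fd(\xi)\le\int_{T_1}f(y_k+x/\e_k,\nabla w_k)\,dx+C(1+|\xi|^q)\delta+o(1).
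\]
This proves \eqref{glue}. Choosing $w_k=\xi x+\e_k\phi(x/\e_k)$ with $\phi$ periodic yields $\fh\ge\fd$, so the two functions coincide.

\smallskip
{\bf Step 2.} Let $u_k\to u$ with $F_{\e_k}(u_k)$ bounded. Up to a subsequence, the measures $f(x/\e_k,\nabla u_k)\,dx$ converge weakly* to a measure $\mu$. Let $x_0$ be a point where $u$ is differentiable in the $L^1$ sense and where the density $d\mu/dx$ exists. A diagonal argument gives $\rho_j\to0$ and $k_j\to\infty$ with $\e_{k_j}/\rho_j\to0$, such that the maps $(u_{k_j}(x_0+\rho_jx)-u(x_0))/\rho_j$ converge to $\nabla u(x_0)x$ in $L^1(T_1)$ and their rescaled energies converge to $\frac{d\mu}{dx}(x_0)$. By \eqref{glue},
\begin{equation}\label{blow}
\frac{d\mu}{dx}\ge\fh(\nabla u)\quad\text{a.e.\ in }Q.
\end{equation}

\smallskip
{\bf Step 3.} Let $u$ be piecewise affine. Fill each piece, up to a set of vanishing measure, with cubes of side $j\e$ carrying rescaled copies of an almost optimal test function for $\fd$. This gives $F''(u)\le\int_Q\fh(\nabla u)\,dx$, and by \eqref{blow} the theorem holds for such $u$. The lower semicontinuity of $F''$ along simple laminates then shows that $\fh$ is rank-one convex. Being finite, it is continuous. Since $\fh\le c_3(1+|\xi|^q)$, the upper bound extends to $W^{1,q}$ by density, and \eqref{blow} gives the lower bound.
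\end{proof}

\section{Incompatibility of small and large gradients}\label{incomp}

\noindent In this section and the next one, $m=n$. Set $K:=2n^{n/2}$, $a:=n^2/(n+1)\in(1,n)$, and
\[
d_1(\xi):=(|\xi|^n-K\det\xi)_+,\qquad d(\xi):=d_1(\xi)+(|\xi|^a-\det\xi)_+ .
\]
The function $d$ vanishes at $0$ and on large matrices of small distortion, and there is a gap between these two sets. For a map $w$ and a ball $B$ we write
\[
V(w,B):=\med_B|\nabla w|^n\,dx .
\]
The first lemma says that, when $d(\nabla w)$ is small on average, smallness of the gradient improves at smaller scales.

\begin{lemma}\label{decay}
There exist $\tau\in(0,1)$ and $C_0\ge1$, depending only on $n$, with the following property. Let $0<\eta\le\tau/(2C_0)$, $j\ge1$ and $w\in W^{1,n}(B_{2^j\rho}(x);\Rb^n)$. Assume that
\[
V(w,B_{2^j\rho}(x))\le\tau\qquad\text{and}\qquad\med_{B_{2^i\rho}(x)}d(\nabla w)\le\eta\quad\text{for }1\le i\le j .
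\]
Then $V(w,B_\rho(x))\le2^{-j}+2C_0\eta$.
\end{lemma}

\begin{proof}
Suppose that the average of $d(\nabla w)$ over $B_2$ is at most $\eta\le1$. Take $\zeta\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$, and let $\bar w$ be the mean of $w$ on $B_2$. The Sobolev conjugate of $a$ is $n^2$, and $1/n^2+(n-1)/a=1$. An integration by parts and the H\"older and Sobolev--Poincar\'e inequalities give
\[
\int\zeta\det\nabla w\le C\int_{B_2}|w-\bar w|\,|\nabla w|^{n-1}\le C\Big(\int_{B_2}|\nabla w|^a\Big)^{n/a}.
\]
We have $|\xi|^n\le K\det\xi+d(\xi)$ and $|\xi|^a\le|\xi|^n+d(\xi)$. Hence
\[
V(w,B_1)\le C_0\big(V(w,B_2)^{n/a}+\eta\big),
\]
and by scaling the same holds for any pair of concentric balls with ratio $2$. Choose $\tau$ with $C_0\tau^{n/a-1}\le1/2$. If $V(w,B_{2s}(x))\le\tau$, then $V(w,B_s(x))\le\frac12V(w,B_{2s}(x))+C_0\eta\le\tau$. The conclusion follows by iteration.
\end{proof}

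The second lemma is a form of unique continuation. If the gradient is small on a fixed portion of each of many concentric balls, then it is small on one of these balls.

\begin{lemma}\label{touch}
For every $D\ge1$ there exists $\beta=\beta(n,D)\in(0,1)$ with the following property. Let $J\ge1$, $\omega>0$, $s_i=2^is_0$ for $0\le i\le J$, and $w\in W^{1,n}(B_{s_J}(x);\Rb^n)$. Assume that
\begin{itemize}
\item[i)] $\med_{B_{s_i}(x)}d_1(\nabla w)\le\omega$ for every $i$;
\item[ii)] every $B_{s_i}(x)$ contains a ball $B$ of radius $s_i/4$ with $V(w,B)\le\omega$;
\item[iii)] $V(w,B_{s_J}(x))\le D^J\omega$.
\end{itemize}
Then $V(w,B_{s_i}(x))\le\omega/\beta$ for some $i$.
\end{lemma}

\begin{proof}
Suppose that the statement fails for $\beta=1/k$, for every $k\ge2$. In the $k$-th counter-example, $V_i:=V(w,B_{s_i}(x))>k\omega$ for all $i$. By iii) we have $V_J<D^JV_0$, so $V_{i+1}\le DV_i$ for some $i<J$. Rescale $B_{s_i}(x)$ to $B_1$ and normalize, using that $d_1$ is $n$-homogeneous. We obtain maps $w_k$ with zero mean on $B_2$, and balls $B'_k\subseteq B_1$ of radius $1/4$, such that
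\[
V(w_k,B_1)=1,\quad V(w_k,B_2)\le D,\quad\med_{B_2}d_1(\nabla w_k)\le\frac1k,\quad V(w_k,B'_k)\le\frac1k .
\]
Up to a subsequence, $w_k\rightharpoonup w_\infty$ in $W^{1,n}(B_2)$ and the balls $B'_k$ converge to a ball on which $w_\infty$ is constant. By Theorem \ref{resh} i), for every non-negative $\zeta\in C_c^\infty(B_2)$,
\[
\int\zeta|\nabla w_\infty|^n\le\liminf_{k\to\infty}\int\zeta|\nabla w_k|^n\le K\int\zeta\det\nabla w_\infty .
\]
Thus $w_\infty$ is quasiregular. If $\zeta=1$ on $B_1$, the middle term is at least $|B_1|$, so $w_\infty$ is not constant. This contradicts Theorem \ref{resh} ii).
\end{proof}

\section{A counter-example in the polyconvex case}\label{poly}

\noindent Let $p>n$ and let $W_0:\Rb^{n\times n}\to[0,+\infty]$ be a Borel function such that
\begin{equation}\label{H}
\left\{\begin{array}{l}
W_0(I)=0,\qquad W_0(\xi)\ge c_1|\xi|^p-c_2,\\[3pt]
W_0(\xi)\le C_\delta(1+|\xi|^p)\ \text{ if }\det\xi\ge\delta,\ \text{ for every }\delta>0,
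\end{array}\right.
\end{equation}
with $c_1,c_2>0$. One example is \eqref{neo}. Replacing $-\log\det\xi$ by $1-\det\xi$ in \eqref{neo}, for all $\xi$, gives a finite example with $p$-growth. Both are polyconvex, isotropic and frame-indifferent, and vanish exactly on $SO(n)$.

\begin{theorem}\label{main}
There exists $q_0=q_0(n)$ such that the following holds. Let $p>n$, $q>\max\{q_0,np/(n-1)\}$ and $R_0\ge\sqrt n$, and let $W_0$ satisfy \eqref{H}. There exist
\begin{itemize}
\item polyconvex functions $\Psi^{(1)},\Psi^{(2)},\Psi^{(3)}\in C^\infty(\Rb^{n\times n})$, depending only on $|\xi|$ and $\det\xi$, with $0\le\Psi^{(i)}(\xi)\le C|\xi|^q$ and $\Psi^{(i)}(\xi)=0$ for $|\xi|\le R_0$,
\item a periodic partition $\chi=(\chi^{(1)},\chi^{(2)},\chi^{(3)})$ independent of $y_1$,
\end{itemize}
such that the mixture $f(y,\xi):=\sum_{i=1}^3\chi^{(i)}(y)\big(W_0(\xi)+\Psi^{(i)}(\xi)\big)$ has no local effective energy.

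More precisely, there are $A=\mathrm{diag}(\lambda,1,\dots,1)$ with $\lambda>1$, a number $E_*$ and an integer $N$ such that:
\begin{itemize}
\item[i)] $F''(x)=0$ and $F''(Ax)\le\fh(A)\le E_*$;
\item[ii)] $F'(u_i)\ge(E_*+1)/N$ for $i=1,\dots,N$, where $u_i$ is a piecewise affine map with gradient $A$ in the slab $\{i-1<Nx_1<i\}$ and $I$ elsewhere;
\item[iii)] $\fd(A)\ge E_*+1$.
\end{itemize}
\end{theorem}

\subsection{A snowflake deformation}
We need a map of small distortion whose gradient blows up uniformly along a line.

\begin{lemma}\label{snow}
There exists $\alpha_0=\alpha_0(n)\in(0,1/2]$ such that, for every $\alpha\in(0,\alpha_0]$, there is a continuous map $\sigma:\Rb^n\to\Rb^n$, smooth on $\{x'\ne0\}$, with $\sigma(x+e_1)=\sigma(x)+e_1$, $\sigma(x)=x$ for $|x'|\ge1$, and
\begin{equation}\label{snow1}
|\nabla\sigma|^n\le K\det\nabla\sigma,\qquad\tfrac12|x'|^{-\alpha}\le|\nabla\sigma|\le2\sqrt n\,|x'|^{-\alpha}\qquad\text{for }0<|x'|\le1 .
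\end{equation}
If $\alpha p<n-1$, then $\sigma\in W^{1,p}_{\rm loc}(\Rb^n;\Rb^n)$.
\end{lemma}

\begin{proof}
Let $\mu:=4^\alpha\le2$ and define $\vartheta\in(0,\pi/2]$ by $\mu(1+\cos\vartheta)=2$. Then $\vartheta\to0$ as $\alpha\to0$. We build the von Koch polygons $g_k:\Rb\to\Cb$, starting from $g_0(t)=t$. The map $g_k$ is affine on each interval $4^{-k}[j,j+1]$. If its derivative there is $w$, then $g_{k+1}$ agrees with $g_k$ at the endpoints and has derivatives $\mu w$, $\mu we^{i\vartheta}$, $\mu we^{-i\vartheta}$, $\mu w$ on the four quarters. Thus $|g_k'|=\mu^k$, consecutive sides of $g_k$ turn by at most $2\vartheta$, and $|g_{k+1}-g_k|\le C\vartheta(\mu/4)^k$. The limit $g$ is continuous and $g(t)-t$ is $1$-periodic.

Given $t\in\Rb$ and $r\in(4^{-k-1},4^{-k}]$, let $w$ be the right derivative of $g_k$ at $t$. Then $r^{-\alpha}/2\le|w|\le r^{-\alpha}$ and
\begin{equation}\label{flat}
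|g(t+s)-g(t)-ws|\le C\vartheta|w|r\qquad\text{for }|s|\le r .
\end{equation}
Let $\varphi$ be an even mollifier supported in $[-1,1]$. Let $\zeta$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set
\[
G(t,r):=t+\zeta(r)\int\big(g(t+rs)-t\big)\varphi(s)\,ds .
\]
Convolution with $\varphi$ preserves affine functions. Letting the derivatives fall on the kernel and using \eqref{flat}, we find
\begin{equation}\label{Gest}
|\partial_tG-w|+|\partial_rG|+r|\partial_t^2G|+r|\partial_r\partial_tG|\le C\vartheta|w|\qquad\text{for }0<r\le1 .
\end{equation}
The cut-off is harmless, because $|g(t)-t|\le C\vartheta$ and $w=1$ for $r\ge1/2$. Define
\[
\sigma_1+i\sigma_2:=G+ix_2\,\partial_tG,\qquad\sigma_j:=|\partial_tG|\,x_j\quad(j\ge3),
\]
where $G$ and $\partial_tG$ are evaluated at $(x_1,|x'|)$. By \eqref{Gest}, $\big|\nabla\sigma-|w|R\big|\le C(n)\vartheta|w|$, where $R$ is the rotation by $\arg w$ in the first two coordinates. This gives \eqref{snow1} for $\vartheta$ small. The map extends continuously to the axis by $(g(x_1),0)$. If $\alpha p<n-1$, its gradient is locally $p$-integrable and it is absolutely continuous on almost every line, so it belongs to $W^{1,p}_{\rm loc}$.
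\end{proof}

\subsection{The materials and the geometry}
Set $q_0:=n/\alpha_0$. The assumption on $q$ allows us to fix $\alpha$, and then $b\ge3n$, such that
\[
\frac nq<\alpha<\min\Big\{\alpha_0,\frac{n-1}p\Big\},\qquad\kappa:=\alpha q-n-\frac{3n^2}b>0 .
\]
Let $D:=2^{n+b}$, let $\tau,C_0,\beta$ be given by Lemmas \ref{decay} and \ref{touch}, and put
\[
\tau_1:=4^{-n}\tau,\qquad C_1:=3\cdot2^nC_0,\qquad L:=4K^{1/(n-a)},\qquad c_0:=(8K+8)^{-1/a}.
\]
Fix $\Lambda\ge8$ so large that
\begin{equation}\label{Lambda}
\begin{gathered}
4^nC_1\Lambda^{-1/2}\le\beta\tau_1,\qquad c_0\Lambda^{1/8}\ge\max\{R_0,2\sqrt n\,L\},\\
c_1\big(\tau_1^{1/n}\Lambda^2\big)^p\ge c_2+1 ,
\end{gathered}
\end{equation}
and set
\[
\eta:=\Lambda^{-n-1/2},\qquad t_j:=\Lambda^{j+1},\qquad\lambda:=Lt_1 .
\]

Take a smooth, convex, nondecreasing function $\theta:\Rb\to[0,\infty)$ which vanishes on $(-\infty,\eta/8]$ and satisfies $s_+-\eta/4\le\theta(s)\le s_+$. Define
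\[
\Phi(\xi):=\theta(|\xi|^n-K\det\xi)+\theta(|\xi|^a-\det\xi).
\]
This function is polyconvex, and $d-\eta/2\le\Phi\le d$. It vanishes for $|\xi|\le c_0\eta^{1/a}$, so it is smooth and $\Phi(\xi)\le C|\xi|^n$. Since $(n+\frac12)/a\le15/8$, we have $\eta^{1/a}\ge\Lambda^{-15/8}$, and therefore
\begin{equation}\label{vanish}
\Phi(\xi/t_j)=0\qquad\text{if }|\xi|\le c_0\Lambda^{1/8}\,t_{j-2}.
\end{equation}
For a parameter $\gamma\ge1$, which will be chosen last, let
\[
\Psi^{(i)}(\xi):=\gamma\sum_{j\ge1,\ j\equiv i\ (\mathrm{mod}\ 3)}t_j^q\,\Phi(\xi/t_j),\qquad i=1,2,3 .
\]
By \eqref{vanish}, only indices with $t_j\le C|\xi|$ contribute, and none does if $|\xi|\le R_0$. Since $q>n$, we get $\Psi^{(i)}(\xi)\le C\sum_{t_j\le C|\xi|}t_j^{q-n}|\xi|^n\le C|\xi|^q$. Hence the $\Psi^{(i)}$ have all the properties listed in the theorem.

Each cell contains one fiber, whose axis is the line parallel to $e_1$ through the center of the cell. When we work near a fiber, we measure $x'$ from its axis. Fix $r_1\le1/(8\lambda)$ with $1/r_1$ an integer, and set
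\[
r_k:=r_1\Lambda^{-(k-1)/\alpha},\qquad S_k:=\{r_{k+1}<|x'|<r_k\}\qquad(k\ge1).
\]
Note that $r_{k+1}\le r_k/8$ and $t_k=t_1(r_1/r_k)^\alpha$. We fill the shell $S_k$ with the material $i\equiv k$ (mod $3$), and the rest of the cell with material $3$. This defines $\chi$ and $f$.

\begin{lemma}\label{upper}
There is a homeomorphism $u_*\in W^{1,p}_{\rm loc}(\Rb^n;\Rb^n)$ such that $u_*-Ax$ is $Q$-periodic and $E_*:=\int_Qf(y,\nabla u_*)\,dy$ is finite and independent of $\gamma$.
\end{lemma}

\begin{proof}
In coordinates centered on the axis, set
\[
u_*(x):=\begin{cases}
\lambda r_1\,\sigma(x/r_1)&\text{if }|x'|\le2r_1,\\
\big(\lambda x_1,\ \phi(|x'|)\,x'/|x'|\big)&\text{if }2r_1\le|x'|\le1/2,\\
Ax&\text{in the rest of the cell},
\end{cases}
\]
where $\phi$ is affine with $\phi(2r_1)=2\lambda r_1$ and $\phi(1/2)=1/2$. Extend $u_*-Ax$ periodically.

For $|x'|>r_1$, the singular values of $\nabla u_*$ lie in $[1/2,\lambda]$, so $|\nabla u_*|\le\sqrt n\,Lt_1$. By \eqref{Lambda} and \eqref{vanish}, $\Psi^{(3)}(\nabla u_*)=0$ there.

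In $S_k$ we have $|\nabla u_*|\le2\sqrt n\,Lt_{k+1}$ by \eqref{snow1}. Hence $\Phi(\nabla u_*/t_j)=0$ in $S_k$ for $j\ge k+3$. Next, if $0<|x'|\le2r_j$, then $\xi:=\nabla u_*/t_j$ satisfies $|\xi|\ge L/4$ and $|\xi|^n\le K\det\xi$. By the choice of $L$ we get $|\xi|^a\le|\xi|^n/K\le\det\xi$, so that
\begin{equation}\label{above}
\Phi(\nabla u_*/t_j)=0\qquad\text{for }0<|x'|\le2r_j .
\end{equation}
This covers the indices $j\le k$ in $S_k$. The indices $k+1$ and $k+2$ do not occur in the material that fills $S_k$. Therefore $f(y,\nabla u_*)=W_0(\nabla u_*)$ a.e. This function is integrable by \eqref{H}, because $\det\nabla u_*$ is bounded away from $0$ and $\alpha p<n-1$.

Finally, $u_*$ is quasiregular and at bounded distance from $Ax$, so it has degree one. By Theorem \ref{resh} ii) it is a homeomorphism.
\end{proof}

\subsection{Propagation along a fiber}
For $k\ge1$ and $z\in\Rb$, let $B^k(z)\subseteq S_k$ be the ball of radius $r_k/4$ centered at $(z,r_k/2,0,\dots,0)$, and let
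\[
Z(z):=(z-2,z+2)\times\{|x'|<r_1\}.
\]
The \emph{energy} of $u$ in a set is the integral of $f(x,\nabla u)$ over that set. We say that $u$ is \emph{low at $(k,z)$} if
\[
V(u/t_k,B^k(z))\le\tau_1 .
\]
The next lemma is the core of the proof.

\begin{lemma}\label{prop}
There exists $c_*>0$, independent of $\gamma$, with the following property. Let $k\ge1$ and $E\ge1$ satisfy
\begin{equation}\label{adm}
E^2r_k^\kappa\le c_*\gamma ,
\end{equation}
and let $u\in W^{1,p}(Z(z);\Rb^n)$ have energy at most $E$ in $Z(z)$. If $u$ is low at one point of $\{k,k+1\}\times[z-1,z+1]$, then it is low at all of them.
\end{lemma}

\begin{proof}
Write $Z:=Z(z)$. The constants below do not depend on $\gamma$, $k$, $E$ or $u$.

\smallskip
{\bf Step 1. Choice of the scales.} By coercivity there is $C_2\ge2$ such that $V(u,B)\le C_2Es^{-n}$ for every ball $B\subseteq Z$ of radius $s$. Let $h:=r_{k+1}/64$, let $J$ be the least integer with $2^{bJ}\ge C_2Eh^{-n}\eta^{-b}$, and set
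\[
R:=2^{-J}h,\qquad\rho:=2^{-3J}h .
\]
Then $2^{-J}<\eta$, and
\begin{equation}\label{apriori}
V(u,B)\le D^J\eta\qquad\text{for every ball }B\subseteq Z\text{ of radius at least }R .
\end{equation}
By minimality, $2^{bJ}\le CEh^{-n}$. Moreover $t_k^{-q}=Ch^{\alpha q}$. If $c_*$ is small, \eqref{adm} therefore gives
\[
\frac{E}{\gamma\,t_k^q\,|B_\rho|}\le\frac C\gamma\,E^{1+3n/b}\,h^{\kappa}\le\frac\eta2 .
\]
For $l\in\{k,k+1\}$ we have $f(x,\xi)\ge\gamma t_l^q\Phi(\xi/t_l)$ in $S_l$, hence $d(\nabla u/t_l)\le\eta/2+f(x,\nabla u)/(\gamma t_k^q)$ there. Consequently, for balls $B\subseteq Z$ of radius at least $\rho$,
\begin{align}
\med_Bd(\nabla u/t_l)&\le\eta&&\text{if }B\subseteq S_l,\label{def1}\\
\med_Bd_1(\nabla u/t_k)&\le\Lambda^n\eta&&\text{if }B\subseteq\overline{S_k\cup S_{k+1}}.\label{def2}
\end{align}
In \eqref{def2} we used that $d_1$ is $n$-homogeneous.

\smallskip
{\bf Step 2. Inside a shell.} Fix $l\in\{k,k+1\}$ and let $w:=u/t_l$. Let $H_l:=Z\cap S_l\cap\{x_2>0\}$, and let $H_l'$ be the set of points of $H_l$ at distance more than $2R$ from $\partial H_l$. The set $H'_l$ is open and connected. We say that \emph{shell $l$ is low} if $V(w,B)\le\tau_1$ for some ball $B\subseteq H_l$ of radius at least $4R$. We claim that in this case
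\begin{equation}\label{verylow}
V(w,B)\le C_1\eta\qquad\text{for every ball }B\subseteq H_l'\text{ of radius at least }\rho .
\end{equation}
Consider the open set
\[
U:=\big\{x:\ \overline B_\rho(x)\subseteq H_l,\ V(w,B_\rho(x))<3C_0\eta\big\}.
\]
It has two properties.
\begin{itemize}
\item[(a)] If $s=2^j\rho$ with $j\ge J$, $B_s(x)\subseteq H_l$ and $V(w,B_s(x))\le\tau$, then $x\in U$. This follows from Lemma \ref{decay}, \eqref{def1} and $2^{-J}<\eta$.
\item[(b)] If $B\subseteq U$ is a ball of radius at least $\rho$, then $V(w,B)\le C_1\eta$. Indeed, $|B\cap B_\rho(y)|\ge2^{-n}|B_\rho|$ for $y\in B$, so Fubini's theorem gives $V(w,B)\le2^n\med_BV(w,B_\rho(x))\,dx$.
\end{itemize}
Let $Y:=\{y\in H_l':\overline B_R(y)\subseteq U\}$, which is open. By (b), it is enough to prove that $Y=H_l'$.

First, $Y$ is not empty. Let $B$ be a ball witnessing that shell $l$ is low. Averaging $V(w,B_{2R}(y))$ over $y$ in the concentric ball of half the radius, we find $y\in H_l'$ with $V(w,B_{2R}(y))\le2^n\tau_1=2^{-n}\tau$. Then $V(w,B_R(x))\le\tau$ for all $x\in\overline B_R(y)$, and $y\in Y$ by (a).

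Second, $Y$ is closed in $H_l'$. If $y\in H_l'$ is a limit of points of $Y$, then $B_R(y)\subseteq U$. Let $x\in\partial B_R(y)$ and $s_i:=2^{i-J}R=2^{i+J}\rho$ for $0\le i\le J$. The ball $B_{s_i}(x)$ lies in $H_l$. It contains a ball of radius $s_i/4\ge\rho$ which lies in $B_R(y)$, and on which $V\le C_1\eta$ by (b). In view of \eqref{def1} and \eqref{apriori}, Lemma \ref{touch} applies with $\omega=C_1\eta$. For some $i$ we get $V(w,B_{s_i}(x))\le C_1\eta/\beta\le\tau$, so $x\in U$ by (a). Hence $y\in Y$, and \eqref{verylow} follows by connectedness.

\smallskip
{\bf Step 3. Across the interface.} We show that if one of the shells $k$, $k+1$ is low, then so is the other. Let $x:=(z,r_{k+1},0,\dots,0)$ and $s_i:=2^{i+4}R$ for $0\le i\le J$, so that $s_J=r_{k+1}/4$. The ball $B_{s_i}(x)$ contains the two balls of radius $s_i/4\ge4R$ centered at $x\pm\frac12s_ie_2$. One lies in $H_k'$ and the other in $H_{k+1}'$. By \eqref{verylow}, on the ball $B$ that lies in the low shell we have
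\[
V(u/t_k,B)\le\omega:=C_1\Lambda^n\eta=C_1\Lambda^{-1/2}.
\]
By \eqref{def2} and \eqref{apriori}, Lemma \ref{touch} applies to $u/t_k$. It gives an index $i$ with $V(u/t_k,B_{s_i}(x))\le\omega/\beta$. On each of the two corresponding small balls $B$, \eqref{Lambda} yields
\[
V(u/t_{k+1},B)\le V(u/t_k,B)\le4^n\omega/\beta\le\tau_1 .
\]
Hence both shells are low.

\smallskip
To conclude, note that for $|z'-z|\le1$ the ball $B^l(z')$ lies in $H_l'$ and has radius at least $4R$. If $u$ is low at some $(l,z')$, then shell $l$ is low, so both shells are low. Since $C_1\eta\le\tau_1$, the lemma follows from \eqref{verylow}.
\end{proof}

We deduce that a fiber either stores energy along its whole length, or resists stretching along its whole length.

\begin{proposition}\label{fiber}
There exist $E_0>0$ and $C_3>0$, independent of $\gamma$, with the following property. Let $M\ge1$ and $\gamma\ge M^2/c_*$. Let $\ell\ge4$, and let $u\in W^{1,p}$ have finite energy $E$ in $(0,\ell)\times\{|x'|<r_1\}$. For integers $j\in[2,\ell-2]$, denote by $b_j$ the mean of $u$ on $B^1(j)$. Then at least one of the following holds:
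\begin{itemize}
\item[a)] $E\ge E_0(\ell-4)$;
\item[b)] $|b_j-b_i|\le t_1|j-i|+C_3M^{1/p-1}E$ for all $i,j$.
\end{itemize}
Moreover, {\rm b)} holds if $\nabla u$ is bounded on $Z(2)$.
\end{proposition}

\begin{proof}
Let $E_j$ be the energy of $u$ in $Z(j)$, so that $\sum_jE_j\le4E$. Since $\kappa>0$, condition \eqref{adm} holds for $\max\{E,1\}$ as soon as $k$ is large. By Lemma \ref{prop}, one of two cases occurs: $u$ is low at $(k,j)$ for all $j$ and all large $k$, or $u$ is not low at $(k,j)$ for any $j$ and any large $k$. If $\nabla u$ is bounded on $Z(2)$, the first case occurs, because $t_k\to\infty$.

Call $j$ \emph{good} if $E_j\le M$. By the choice of $\gamma$, condition \eqref{adm} holds for $M$ and every $k\ge1$. So if $j$ is good, Lemma \ref{prop} shows that $u$ is either low at all points $(k,z)$ with $k\ge1$ and $|z-j|\le1$, or at none of them.

In the second case, $u$ is therefore not low at $(1,j)$ for good $j$. By H\"older's inequality and \eqref{Lambda}, $\med_{B^1(j)}f(x,\nabla u)\ge1$, whence $E_j\ge|B_{r_1/4}|$. The same bound is trivial if $j$ is not good. Summing over $j$ gives a) with $E_0:=|B_{r_1/4}|/4$.

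In the first case we use
\[
|b_{j+1}-b_j|\le\int_j^{j+1}\med_{B^1(z)}|\nabla u|\,dx\,dz .
\]
If $j$ is good, the right-hand side is at most $\tau_1^{1/n}t_1\le t_1$. Otherwise, by coercivity, it is at most $C(1+E_j)^{1/p}\le C'M^{1/p-1}E_j$. Summing gives b).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The constants $E_*$, $E_0$ and $C_3$ do not depend on $\gamma$. Choose an integer $N$ and a number $M\ge1$ such that
\begin{equation}\label{NM}
NE_0\ge E_*+1,\qquad C_3M^{1/p-1}\le\frac1{E_*+1},
\end{equation}
and then fix $\gamma\ge\max\{1,M^2/c_*\}$. Recall that $\lambda-t_1\ge1$.

\smallskip
{\bf Step 1. Proof of i).} We have $f(y,I)=0$. The rest follows from Lemma \ref{upper} and \eqref{RL}.

\smallskip
{\bf Step 2. Proof of ii).} Let $\e_k\to0$ and $v_k\to u_i$ in $L^1(Q)$ with $F_{\e_k}(v_k)$ bounded. Since $p>n$, the convergence is uniform. Put $\ell:=1/\e_k$ and $u(x):=\ell\,v_k(x/\ell)$ on $(0,\ell)^n$. This cube contains at least $\lfloor\ell\rfloor^{n-1}$ disjoint fibers of length $\ell$. Let $E$ be the energy of $u$ in one of them, and apply Proposition \ref{fiber}.

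In case a), \eqref{NM} gives $E\ge(E_*+1)(\ell-4)/N$. In case b), take two indices within distance $3$ of $(i-1)\ell/N$ and $i\ell/N$ respectively. By uniform convergence, the corresponding means differ by at least $\lambda\ell/N-o(\ell)$, where the error is uniform over the fibers. Hence
\[
\frac{\lambda\ell}N-o(\ell)\le\frac{t_1\ell}N+\frac E{E_*+1}.
\]
In both cases $E\ge(E_*+1)\ell/N-o(\ell)$. Summing over the fibers and dividing by $\ell^n$, we obtain ii).

\smallskip
{\bf Step 3. Proof of iii).} Let $\phi\in W_0^{1,p}((0,j)^n;\Rb^n)$ be such that $Ax+\phi$ has finite energy. Let $E$ be its energy in one of the $j^{n-1}$ fibers. Place $k$ copies of $\phi$ in a row in the direction $e_1$, extend by zero over a length $4$ at both ends, and add $Ax$. Since $f(\cdot,A)$ is bounded, the resulting map has energy $kE+O(1)$ in the extended fiber. Its gradient is bounded on the first piece, so alternative b) holds. Comparing the two ends gives
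\[
(\lambda-t_1)\,kj\le\frac{kE+O(1)}{E_*+1}.
\]
Letting $k\to\infty$ we get $E\ge(E_*+1)j$. Summing over the fibers proves iii).

\smallskip
{\bf Step 4. Conclusion.} Suppose that the $\G$-limit $F$ of some subsequence is given by a density $f^*$ on piecewise affine maps. Then
\[
E_*+1\le\sum_{i=1}^NF(u_i)=\int_Qf^*(x,A)\,dx+(N-1)\int_Qf^*(x,I)\,dx\le E_*,
\]
which is absurd.\qed

\begin{remark}
With $W_0$ given by \eqref{neo}, the three materials are isotropic, frame-indifferent and polyconvex. They are smooth on $\{\det\xi>0\}$, vanish exactly on $SO(n)$, and satisfy the hypotheses of the existence theory of \cite{Ba}. With the finite example that follows \eqref{H}, the mixture satisfies \eqref{pq}. Hence the exponent $np/(n-1)$ in Theorem \ref{positive} cannot be increased when $p>n$ and $np/(n-1)\ge q_0$.
\end{remark}

\begin{remark}
The upper bounds in i) are obtained with homeomorphisms, the maps $u_i$ are homeomorphisms, and the lower bounds hold for all Sobolev maps. The theorem therefore remains true if interpenetration of matter is forbidden.
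\end{remark}

\begin{remark}
The limit is not even subadditive as a set function. Cover $Q$ by $U_1:=\{x_1<1/N\}$, $U_2:=\{x_1>1/N\}$ and a thin open slab $U_3$ around their interface. Then $F''(u_1,U_1)\le E_*/N$ by \eqref{RL}, $F''(u_1,U_2)=0$, and $F''(u_1,U_3)\le C|U_3|$. If $U_3$ is thin enough, the sum is smaller than $F'(u_1,Q)$.
\end{remark}

\begin{remark}
The discontinuities of $\chi$ play no role. Take smooth non-negative functions $\zeta_k$, equal to $1$ on $[r_{k+1},r_k]$ and supported in $(r_{k+1}/2,2r_k)$. The periodic integrand
\[
W_0(\xi)+\gamma\sum_{k\ge1}\zeta_k(|y'|)\,t_k^q\,\Phi(\xi/t_k)
\]
is smooth in $(y,\xi)$ wherever $W_0$ is, since the sum is locally finite in $\xi$. It satisfies i)--iii) as well. Indeed, the upper bound follows from \eqref{above}, and the lower bounds used only the term of index $k$ in $S_k$.
\end{remark}

\section{A counter-example in the convex case}\label{cvx}

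\noindent In Section \ref{poly} each fiber carries a binary choice. For convex integrands the same role can be played by the residue of a pole.

\begin{theorem}\label{convex}
Let $n=3$, $m=2$, $1<p<2$ and $1/p-1/q>1/2$. There exists a periodic Carath\'eodory function $f$, convex in $\xi$ and satisfying \eqref{pq}, which has no local effective energy.
\end{theorem}

\begin{proof}
Write $z=x_2+ix_3$ and identify the target $\Rb^2$ with $\Cb$. Fix $\nu$ with $2/q<\nu<2/p-1$; note that $\nu<1$ and $q>2$. Define $\Theta:\Cb\to\Cb$ by requiring that $\Theta(z)-z$ be $\Zb[i]$-periodic, that $\Theta(z)=z|4z|^{\nu-1}$ for $|z|\le1/4$, and that $\Theta(z)=z$ outside the translates of this disk. Then $\Theta\in W^{1,2}_{\rm loc}$ is a homeomorphism, and $\mu:=\Theta_{\bar z}/\Theta_z$ is periodic with $|\mu|<1$. For $\gamma\ge1$ let
\[
f(y,\nabla u):=|\nabla u|^p+|\partial_1u|^q+\gamma\,|u_{\bar z}-\mu(y)\,u_z|^q .
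\]

\smallskip
{\bf Step 1. Affine maps have energy bounded independently of $\gamma$.} Let $\zeta$ be the Weierstrass zeta function of $\Zb[i]$. It has simple poles at the lattice points, and $\zeta(z)-\pi\bar z$ is periodic. Near a pole, $|\nabla(\zeta\circ\Theta)|\le C|z|^{-1-\nu}$, so $\zeta\circ\Theta\in W^{1,p}_{\rm loc}$. Given an affine map $\xi x=a_1x_1+a_2z+a_3\bar z$, consider
\[
u:=a_1x_1+a_2\Theta+\frac{a_3}\pi\,\zeta\circ\Theta .
\]
Then $u-\xi x$ is periodic and $u_{\bar z}=\mu u_z$ a.e. By \eqref{RL},
\begin{equation}\label{cvxup}
F''(\xi x)\le C(1+|\xi|^q)\qquad\text{with $C$ independent of }\gamma .
\end{equation}

\smallskip
{\bf Step 2. A conservation law.} Set $J(u,v):=u_{\bar z}v_z-u_zv_{\bar z}$. If $u\in W^{1,1}(Q)$, $\psi\in C_c^\infty(Q)$ and $v=v(z)$ is Lipschitz near the support of $\psi$, integration by parts gives
\begin{equation}\label{ibp}
\int_Q\partial_1\psi\,J(u,v)=\int_Q\partial_1u\,J(\psi,v)=-\int_Qv\,J(u,\partial_1\psi).
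\end{equation}
Now let $F_\e(u)<\infty$ and $\Theta_\e(z):=\e\Theta(z/\e)$. Then
\[
J(u,\Theta_\e)=(\Theta_\e)_z\,\big(u_{\bar z}-\mu(z/\e)u_z\big)
\]
is integrable, with $L^1$ norm at most $C(F_\e(u)/\gamma)^{1/q}$.

The first equality in \eqref{ibp} remains true for $v=\Theta_\e$. To see this, multiply $\psi$ by a function of $z$ which vanishes within distance $\delta$ of $\e\Zb[i]$, equals $1$ beyond distance $2\delta$, and has gradient at most $C/\delta$. By H\"older's inequality, the extra term is at most $C_\e\|\partial_1u\|_{L^q}\,\delta^{\nu-2/q}$, and it tends to $0$ with $\delta$.

The second equality in \eqref{ibp} remains true for $v=\Theta_\e-z$ by mollification, because $\partial_1u\in L^2$ and $v\in W^{1,2}\cap C^0$. Combining these two facts with \eqref{ibp} for $v=z$, we obtain
\[
\int_Q\partial_1\psi\;u_{\bar z}=\int_Q\partial_1\psi\,J(u,\Theta_\e)+\int_Q(\Theta_\e-z)\,J(u,\partial_1\psi).
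\]
Since $|\Theta_\e-z|\le C\e$, the last term vanishes in the limit along sequences of bounded energy. Therefore
\begin{equation}\label{cvxlow}
F'(u)\ge c_\psi\,\gamma\,\Big|\int_Q\partial_1\psi\;u_{\bar z}\Big|^q
\end{equation}
for every $u\in W^{1,p}$, with $c_\psi>0$ independent of $\gamma$.

\smallskip
{\bf Step 3. Conclusion.} Choose $\psi$ with $\int_Q\psi\ne0$. Choose a piecewise affine $u$ so close to $x_1\bar z$ that the integral in \eqref{cvxlow} is not zero, and let $\xi_1,\dots,\xi_k$ be the values of its gradient. If a $\G$-limit $F$ were given by a non-negative density, we would have $F(u)\le\sum_jF(\xi_jx)$. By \eqref{cvxup} this sum is bounded independently of $\gamma$, which contradicts \eqref{cvxlow} when $\gamma$ is large.
\end{proof}

\end{document}
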